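\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand\R{{\mathbf{R}}}
\newcommand\Z{{\mathbf{Z}}}
\newcommand\HH{{\mathbf{H}}}
\newcommand\II{{\mathbf{I}}}
\newcommand\dd{{\mathbf{d}}}
\newcommand\eps{\varepsilon}
\newcommand\len{\operatorname{len}}
\newcommand\vol{\operatorname{vol}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\begin{document}

\title{A near-polynomial Freiman theorem for solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tao showed that a set of doubling $K$ in a solvable group of derived length $l$ is $O_{K,l}(1)$-controlled by a coset nilprogression. We show that the rank and step may be taken to be $O(\log K)$, and the control constant to be $K^{O(l\log\log K)}$. For progressions of this rank the dependence on $K$ is best possible, already in abelian groups. We also obtain the bound $K^{O((\log\log K)^2)}$ in all solvable and residually solvable groups, whatever the derived length. In any solvable group, the set is covered by $K^{O(\log\log K)}$ cosets of a finite-by-nilpotent subgroup.
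\end{abstract}

\maketitle

\section{Introduction}

A finite non-empty subset $A$ of a group has \emph{doubling at most $K$} if $|A^2|\le K|A|$. We always take $K\ge16$, so that $\log\log K\ge1$. We write $A^{\pm m}:=(A\cup\{1\}\cup A^{-1})^m$. As in \cite{tao}, $A$ is \emph{$M$-controlled} by a set $B$ if $|B|\le M|A|$ and $A\subset XB\cap BX$ for some $X$ with $|X|\le M$.

By the theorems of Freiman and of Green and Ruzsa \cite{gr}, sets of small doubling in abelian groups are controlled by coset progressions. Tao extended this to solvable groups.

\begin{theorem}[Freiman's theorem for solvable groups]\cite{tao}
A set $A$ of doubling at most $K$ in a solvable group of derived length at most $l$ is $O_{K,l}(1)$-controlled by a coset nilprogression of ranks $O_{K,l}(1)$ contained in $A^{\pm O_{K,l}(1)}$.
\end{theorem}

The bounds in \cite{tao} are iterated towers, and a footnote there raises the possibility of polynomial bounds. The progressions in \cite{tao} carry a finite group at each level of the derived series. Tao suggested that these groups could be gathered into a single normal subgroup. We use this form of the definition, which became standard with \cite{bgt}.

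\begin{definition}[Coset nilprogression]
Given group elements $u_1,\dots,u_r$ and reals $N_1,\dots,N_r>0$, let $P(u;N)$ be the set of values of words in the $u_i^{\pm1}$ in which $u_i$ and $u_i^{-1}$ together occur at most $N_i$ times. Suppose that the $u_i$ normalise a finite subgroup $H$, and that modulo $H$ they generate a nilpotent group of step $s$. Then $HP(u;N)$ is a \emph{coset nilprogression} of \emph{rank} $r$ and \emph{step} $s$.
\end{definition}

Our main result is the following. All implied constants in this paper are absolute and effective.

\begin{theorem}[Near-polynomial Freiman theorem]\label{main}
Let $A$ have doubling at most $K$ in a solvable group of derived length at most $l$, where $l\ge1$. Put $l_*:=\min(l,\log\log K)$. Then $A$ is $M$-controlled by a coset nilprogression $Q$ of rank and step $O(\log K)$, where
$$M=K^{O(l_*\log\log K)}.$$
Moreover $|Q^3|\le M|Q|$, and $Q\subset A^{\pm m}$ with $m=(\log K)^{O(l_*)}$.
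\end{theorem}

\begin{remark}
For bounded $l$ we have $M=K^{O(\log\log K)}$. If the rank is to be $O(\log K)$, this cannot be improved even for $l=1$. We deduce this from an example of Lovett and Regev \cite{lr} in Appendix \ref{lower}. Note also that in a torsion-free group the subgroup $H$ is necessarily trivial.
\end{remark}

\begin{corollary}[Residually solvable groups]\label{resid}
Theorem \ref{main} holds in every residually solvable group, with $l_*:=\log\log K$.
\end{corollary}

If one asks only for a subgroup, then the derived length disappears from the bound.

\begin{theorem}[Covering by cosets]\label{cosets}
A set of doubling at most $K$ in a solvable group is covered by $K^{O(\log\log K)}$ left cosets of a subgroup which, modulo a finite normal subgroup, is finitely generated torsion-free nilpotent of Hirsch length $O(\log K)$.
\end{theorem}

\begin{remark}
We do not know whether the factor $l_*$ can be removed from Theorem \ref{main}, or whether $K^{O(1)}$ cosets suffice in Theorem \ref{cosets}. Without solvability, $K^{c\log\log K}$ cosets can be necessary \cite{eberhard}. We do not place $Q$ in a bounded power of $A$, nor in the normal form of \cite{bgt}.
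\end{remark}

The proofs start from an auxiliary result which holds in every group.

\begin{proposition}[Slowly growing subsets]\label{slowset}
Let $A$ have doubling at most $K$ in an arbitrary group, and let $N\ge\log K$ be an integer. Then there is $A'\subset A$ with
$$|A'|\ge N^{-O(\log K)}|A|,\qquad |(A'A'^{-1})^N|\le N^{O(\log K)}|A|.$$
\end{proposition}

\subsection{Connections with other Freiman theorems}

Breuillard, Green and Tao \cite{bgt} proved a Freiman theorem in all groups, with an ineffective control constant. Jing and Tran \cite{jt} have announced the bound $\exp(\log^{O(1)}K)$, and report an independent proof by Gupta; see also \cite{quant}. Earlier, Tointon obtained polylogarithmic ranks in nilpotent groups of fixed step \cite{t1}, and explicit bounds in residually nilpotent groups \cite{t2}. In abelian groups, Raghavan \cite{raghavan} obtained $\exp(O_\eps(\log^{1+\eps}K))$, using convex progressions of dimension $O_\eps(\log^{1+\eps}K)$. Theorem \ref{main} improves the control constant in each of these results for solvable groups. Polynomial bounds for covering by cosets are known in more restricted settings, notably abelian groups of bounded exponent \cite{ggmt} and linear groups of bounded dimension \cite{emps}.

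Proposition \ref{slowset} is related to lemmas of Sanders \cite{sanders} and of Croot and Sisask \cite{cs}. They place an $N$-fold product inside a fourth power, at the price of a density exponentially small in a power of $N$. Our proof combines entropy minimisation as in \cite{ggmt}, sampling as in \cite{cs}, and an entropic form of dependent random choice.

The induction along the derived series follows the plan of \cite{tao}. Section \ref{milnor-sec} adapts growth arguments of Milnor \cite{milnor}, Wilson \cite{wilson}, and Eberhard and Maini \cite{em}. The commutator estimate and the double smoothing in Sections \ref{chart-sec} and \ref{concl-sec} go back to Gleason \cite{gleason}; compare \cite{bgt} and \cite{jt}. Section \ref{lattice-sec} uses a Bohr set argument from \cite{gr} and a trace congruence in the spirit of Dobrowolski \cite{dob}.

\subsection{Notation}

We write $X\ll Y$ for $X=O(Y)$. The letters $C$ and $c$ denote large and small positive absolute constants unless defined otherwise. We put $[g,h]:=g^{-1}h^{-1}gh$, and iterated commutators are left-normed. The derived series is $\Gamma=\Gamma^{(0)}\ge\Gamma^{(1)}\ge\dots$.

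We use Ruzsa's covering lemma: $X$ is covered by $|XY|/|Y|$ left translates of $YY^{-1}$. We also use two facts about solvable linear groups. A solvable linear group of degree $d$ over any field has derived length $O(\log 2d)$ \cite{newman}. A completely reducible solvable subgroup of $GL_d(\mathbf F_p)$ has order at most $p^{9d/4}$ (the P\'alfy--Wolf theorem, see \cite[Theorem 3.5]{mw}).

\section{Properties of charts}\label{chart-sec}

It is convenient to run the induction on the following object rather than on progressions.

\begin{definition}[Chart]
A \emph{chart} of dimension $d$ on a group consists of a finite symmetric set $U\ni1$, its \emph{domain}, and a map $F:U\to\R^d$ with $F(g^{-1})=-F(g)$. Write $|g|$ for the Euclidean norm of $F(g)$, and $B(t):=\{g\in U:|g|\le t\}$. We require:
\begin{itemize}
\item[(C1)] If $g,h\in B(1)$, then $gh\in U$ and $|F(gh)-F(g)-F(h)|\le|g||h|$.
\item[(C2)] If $g_0,\dots,g_d\in B(1/10)$, then $F([g_0,\dots,g_d])=0$.
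\end{itemize}
The \emph{size} of the chart is $|B(1/10)|$.
\end{definition}

We record some consequences of (C1). Since $1+|gh|\le(1+|g|)(1+|h|)$,
\begin{equation}\label{prod}
g_1\cdots g_k\in B\Big(2\sum|g_i|\Big)\quad\text{whenever }\sum|g_i|\le1/2.
\end{equation}
If $g,g'\in B(1/4)$ and $h=g^{-1}g'$, then
\begin{equation}\label{quot}
|F(g')-F(g)-F(h)|\le|g||h|,\qquad\text{so}\qquad|h|\le\tfrac43|F(g')-F(g)|.
\end{equation}
Applying this to the pair $hg,gh$ gives
\begin{equation}\label{comm}
|[g,h]|\le3|g||h|\quad\text{for }g,h\in B(1/10).
\end{equation}
In particular (C2) makes sense. The set $B(0)$ is a finite subgroup normalised by $B(1/10)$, and $F$ is constant on $gB(0)$ for $g\in B(1)$. Covering the unit ball of $\R^d$ by sets of diameter $t/2$ and using \eqref{quot}, we also obtain
\begin{equation}\label{doub}
|B(t)|\ge(ct)^d|B(1/10)|\quad\text{for }0<t\le1/10.
\end{equation}

The next lemma is a substitute for Minkowski's second theorem.

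\begin{lemma}[Charts contain large nilprogressions]\label{mink}
For any chart of dimension $d$ there is a coset nilprogression $HP(u;N)$ of rank and step at most $d$ such that $HP(u;2N)\subset U$ and $|HP(u;N)|\ge(d+1)^{-O(d)}|B(1/10)|$.
\end{lemma}

\begin{proof}
Let $H:=B(0)$. We may assume $d\ge1$. Put $\delta:=1/(10d)$ and $\eps:=c/d^2$. For as long as possible, choose $u_j$ of least norm among those $g\in B(\eps)\setminus H$ for which the projection of $F(g)$ to the span of $F(u_1),\dots,F(u_{j-1})$ has length at most $\delta|g|$. This produces $u_1,\dots,u_r$ with $r\le d$ and $|u_1|\le\dots\le|u_r|$. Set $N_i:=\eps/(d|u_i|)$. The bound on the step follows from (C2), and $HP(u;2N)\subset U$ by \eqref{prod}.

Let $e_1,\dots,e_r$ be the Gram--Schmidt orthonormalisation of the $F(u_i)$. If $h\in B(\eps)\setminus H$, then by construction the projection of $F(h)$ to the span of $\{e_i:|u_i|\le|h|\}$ is longer than $\delta|h|$. So $|\langle F(h),e_i\rangle|>\delta|h|/\sqrt d$ for some $i$ with $|u_i|\le|h|$. By \eqref{quot}, any $g,g'\in B(\eps/3)$ with $g^{-1}g'\notin H$ therefore satisfy $|\langle F(g')-F(g),e_i\rangle|>\eps|u_i|$ for some $i$. Hence
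$$|B(\eps/3)|\le|H|\prod_i\frac2{|u_i|}\le(2d/\eps)^d|H|\prod_iN_i.$$

In view of \eqref{doub}, it remains to show that the products $u^n:=u_1^{n_1}\cdots u_r^{n_r}$ with $|n_i|\le N_i$ are distinct modulo $H$. We have $aub=ab\cdot u[u,b]$. So by (C1) and \eqref{comm}, increasing $n_i$ by one changes $F(u^n)$ by $F(u_i)+O(\eps|u_i|)$. Let $n\ne n'$, and let $T$ be the largest of the numbers $|n_i-n_i'||u_i|$. Taking the inner product with the corresponding unit vector $F(u_i)/|u_i|$ gives
$$|F(u^n)-F(u^{n'})|\ge T(1-d\delta-O(d\eps))>0.\qedhere$$
\end{proof}

\section{The key propositions}\label{key-sec}

Let $L$ be a sufficiently large integer. A finite symmetric generating set $S\ni1$ of a group $\Gamma$ is \emph{$n$-slow} if $S^n$ is covered by $e^L$ left translates of $S$. This property passes to quotients, where we keep the name $S$ for the image. The next two propositions hold with $R:=L^C$ for a suitable absolute integer $C$.

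\begin{proposition}[Reducing the derived length]\label{reduce}
If $\Gamma$ is solvable and $S$ is $R$-slow, then there is a normal subgroup $H_0\subset S^R$ such that $\Gamma/H_0$ has derived length at most $C\log L$.
\end{proposition}

\begin{proposition}[Lifting a chart]\label{lift}
Let $\Gamma$ be solvable, let $m\ge2$, and let $S$ be $Rm$-slow. Let $V$ be an abelian normal subgroup. Suppose that $\Gamma/V$ has a chart of dimension $d\le L$ and size $s$, with domain in $S^m$. Then $\Gamma$ has a chart of dimension $d+D$ and size at least $L^{-C(d+D)}|S^2\cap V|s$, with domain in $S^{Rm}$, where
$$L^D\le|S^{Rm}\cap V|/|S^m\cap V|.$$
\end{proposition}

We now deduce Theorem \ref{main} from these results and Proposition \ref{slowset}. Put
$$L:=\lceil C'\log^2K\rceil,\qquad l':=\min(l,\lceil C\log L\rceil),\qquad n:=R^{4l'},$$
where $C'$ is a large constant. Apply Proposition \ref{slowset} with $N=2n+1$. Set $S_0:=A'A'^{-1}$, $S:=S_0^2$ and $\Gamma:=\langle S\rangle$. Then
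$$|A|,\ |S_0^{2n+1}|\le e^\kappa|A'|,\qquad\text{where }\kappa=O(l'\log L\log K).$$
By the covering lemma, $S^n$ is covered by $e^\kappa$ left translates of $S$. If $C'$ is large enough then $\kappa\le L$, so $S$ is $n$-slow. Ruzsa's triangle inequality gives $|A^{-1}A|\le K^2|A|$. So the covering lemma also shows that
\begin{equation}\label{coverA}
A\text{ and }A^{-1}\text{ are each covered by }K^2e^\kappa\text{ left translates of }S_0.
\end{equation}

Let $\bar\Gamma:=\Gamma/H_0$ be as in Proposition \ref{reduce}, and let $\bar S$ be the image of $S$. The derived length of $\bar\Gamma$ is at most $l'$. For $0\le i<l'$, let $E_i(t)$ be the image of $\bar S^t\cap\bar\Gamma^{(i)}$ in $V_i:=\bar\Gamma^{(i)}/\bar\Gamma^{(i+1)}$. Multiplying representatives gives $\prod_i|E_i(t)|\le|\bar S^{l't}|$. Counting fibres gives $|\bar S|\le\prod_i|E_i(2)|$. Therefore
\begin{equation}\label{layers}
\sum_i\log\frac{|E_i(t)|}{|E_i(2)|}\le\kappa\quad\text{whenever }l't\le n.
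\end{equation}
By telescoping over $1\le j\le l'$, we find $j$ in this range with
$$\sum_i\log\frac{|E_i(R^{i+j+1})|}{|E_i(R^{i+j})|}\le\frac\kappa{l'}.$$

Start from the trivial chart on the trivial group. For $i=0,\dots,l'-1$, apply Proposition \ref{lift} to $V_i\le\bar\Gamma/\bar\Gamma^{(i+1)}$ with $m=R^{i+j}$. The dimension never exceeds $\kappa/(l'\log L)$, which is at most $L$ and is $O(\log K)$. Pull the final chart back to $\Gamma$. Its domain lies in $S^{\lfloor n/3\rfloor}$, and its size is at least $e^{-O(\kappa)}|\bar S||H_0|\ge e^{-O(\kappa)}|S|$.

Let $Q_1=HP(u;N)$ be given by Lemma \ref{mink}, and put $Q:=HP(u;2N)\supset Q_1Q_1^{-1}$. Then $|Q_1|\ge e^{-O(\kappa)}|A|$, while $Q^3$ and $S_0Q_1$ lie in $S^n$, which has size at most $e^\kappa|A|$. So $S_0$ is covered by $e^{O(\kappa)}$ left translates of $Q$. Since $Q$ is symmetric, \eqref{coverA} shows that $Q$ $e^{O(\kappa)}$-controls $A$. Finally $\log L\ll\log\log K$ and $l'\ll l_*$, and Theorem \ref{main} follows.

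\section{Obtaining a slowly growing set}

In this section we prove Proposition \ref{slowset}. Random variables are finitely supported, and $\HH$ and $\II$ denote entropy and mutual information. Let $\xi$ be uniform on $A$ and independent of everything else. For group-valued $X,Y$ with any joint law, and $q\ge1$, define
\begin{align*}
h(X)&:=\HH(X\xi)-\log|A|\ge0,\\
\dd(Y;X)&:=\II(Y;X)+\II(Y;YX)=\HH(X)+\HH(YX)-2\HH(YX|Y),\\
\Phi_q(Y,X)&:=q\,\dd(Y;X)+2h(X)+\log|A|-\HH(Y).
\end{align*}
Conditional versions of these quantities are defined by averaging. Since $\HH(YX\xi)\le\HH(X\xi)+\II(Y;YX\xi)$, we have
\begin{equation}\label{hmove}
h(YX)\le h(X)+\dd(Y;X).
\end{equation}
Also $\HH(Y)\le\HH(X)+\II(Y;YX)$, which gives
\begin{equation}\label{philow}
\Phi_q(Y,X)\ge(q-1)\dd(Y;X)+h(X).
\end{equation}
Let $W(q):=\inf\Phi_q$. This is non-negative and non-decreasing in $q$. Taking $X,Y$ independent and uniform on $A$ gives $W(q)\le(q+2)\log K$. We shall improve this to $O(\log K\log q)$. In the following lemma it is essential that the coefficient of $\log q$ is exactly one.

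\begin{lemma}[Squaring the parameter]\label{square}
Let $q$ be a large integer and $\eps>0$. Suppose that $\Phi_q(Y_*,X_*)\le W(q)+\eps$ and $\eps_*:=\dd(Y_*;X_*)\le\eps$. Then, with $q':=\lfloor q^2/\log q\rfloor$,
$$W(q')\le W(q)+q\eps(\log q+O(1)).$$
\end{lemma}

\begin{proof}
Put $P:=Y_*X_*$. Replacing $(Y_*,X_*)$ by $(Y_*^{-1},P)$ if necessary, we may assume that $\II(Y_*;P)\le\eps/2$. By \eqref{hmove} we still have $\Phi_q(Y_*,X_*)\le W(q)+3\eps$. Conditioning does not increase $h$. So for any $Y,X,F$ such that $X$ has the law of $X_*$,
\begin{equation}\label{ext}
q\big(\dd(Y;X|F)-\eps_*\big)\ge\HH(Y|F)-\HH(Y_*)-3\eps.
\end{equation}

\emph{Step 1: set-up.} Let $Y_1,Y_2,\dots$ be conditionally independent copies of $Y_*$ given $P$. Put $y:=\HH(Y_*|P)\ge\HH(Y_*)-\eps$. Since $\II(P;Y_1,Y_2)\le2\II(P;Y_*)$,
\begin{equation}\label{pair}
\II(P;Y_1,Y_2)\le\eps,\qquad\HH(P|Y_1,Y_2)\ge\HH(X_*)-\eps_*.
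\end{equation}
Put $G:=Y_1^{-1}$, and for $m\ge1$ define
$$\Omega_m:=(P,GY_2,\dots,GY_m),\qquad a_m:=\II(G;GY_{m+1}|\Omega_m)=\HH(GY_{m+1}|\Omega_m)-y.$$
Here we used that $G,Y_{m+1},Y_{m+2},\dots$ are independent given $\Omega_m$. Write $Z_j:=GY_{m+1+j}$ for $j\ge0$. By exchangeability and the chain rule,
\begin{equation}\label{am}
\II(Z_j;Z_0,\dots,Z_{j-1}|\Omega_m)=a_m-a_{m+j},\qquad\HH(G|\Omega_m)=y-\sum_{i<m}a_i.
\end{equation}
In particular $\delta_m:=a_m-a_{m+1}\ge0$. By \eqref{pair} we have $\dd(Y_1^{-1}Y_2;Y_2^{-1}P)\le2\eps_*$, so \eqref{ext} gives $a_1\le(q+4)\eps$.

Fix $m$. By a \emph{sample} for $(Z_0,Z_j)$ we mean $x=GP'$, where $P'$ is drawn afresh from the conditional law of $P$ given $(Y_{m+1},Y_{m+1+j})$. Both $Z_0^{-1}x$ and $Z_j^{-1}x$ have the law of $X_*$. In Steps 2 and 4, all quantities other than those of $X_*$ and $Y_*$ are understood to be conditioned on $\Omega_m$.

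\emph{Step 2: a recursive inequality for $a_m$.} Let $B_j$ be a list of $n$ independently drawn samples for $(Z_0,Z_j)$. Put $F_j:=(B_1,\dots,B_{j-1})$ and $b_n:=\II(Z_0;B_1)$.

By \eqref{pair}, $\II(Z_0,Z_1;B_1|G)\le n\eps$. The variables $Z_0,Z_1$ play symmetric roles and are independent given $G$, so $\II(Z_0;B_1|G)\le n\eps/2$. The $B_j$ are independent given $(G,Z_0)$. Hence
\begin{equation}\label{blocks}
\II(Z_0;B_1,\dots,B_j)\le a_m+jn\eps/2.
\end{equation}

Write $B_j=(x_1,\dots,x_n)$. The chain rule gives
$$\sum_{t=1}^n\dd(Z_0;Z_0^{-1}x_t|F_j,x_{<t})\le\II(Z_0;B_j|F_j)+n\HH(X_*)-\HH(B_j|Z_0,F_j).$$
By \eqref{pair}, $\HH(B_j|G,Z_0,Z_j,F_j)\ge n(\HH(X_*)-\eps_*)$. Bounding each term on the left from below by \eqref{ext}, we obtain
\begin{equation}\label{star}
\II(B_j;G,Z_j|Z_0,F_j)\le\II(Z_0;B_j|F_j)+\frac1q\sum_{t=1}^n\big(\II(Z_0;F_j,x_{<t})-a_m+4\eps\big).
\end{equation}
By \eqref{blocks}, the last term is at most $5jn^2\eps/q$.

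First take $j=1$. The left side of \eqref{star} is at least $b_n-\delta_m+s$, where $s:=\II(B_1;G|Z_0,Z_1)\ge0$. Thus, with $b_0:=0$,
\begin{equation}\label{first}
\sum_{t=0}^{n-1}(a_m-b_t-4\eps)\le q\delta_m,\qquad s\le\delta_m+5n^2\eps/q.
\end{equation}

For general $j$, the left side of \eqref{star} is at least $b_n-\II(Z_j;Z_0,F_j)$. The variable $Z_j$ is independent of $F_j$ given $(G,Z_{<j})$. So
$$\II(Z_j;Z_0,F_j)\le\II(Z_j;Z_{<j})+\II(G;F_j|Z_{<j})\le a_m-a_{m+j}+(j-1)s.$$
Now average \eqref{star} over $1\le j\le J$, and use \eqref{blocks} and \eqref{first}. For every $n$ this gives
$$b_n\le n\eps/2+a_m/J+(a_m-a_{m+J})+J\delta_m+10Jn^2\eps/q.$$
Insert this bound, for each $t<n$, into the first inequality of \eqref{first}. For $m\le q$, choose $n=\lceil2q/m\rceil$ and $J=\lceil\sqrt m\rceil$. The result is
\begin{equation}\label{rec}
a_m\le\frac{m\delta_m}2+\frac{q\eps}{2m}+(a_m-a_{m+\lceil\sqrt m\rceil})+O\Big(\eps+\frac{a_m}{\sqrt m}+\sqrt m\,\delta_m+\frac{q\eps}{m^{3/2}}\Big).
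\end{equation}

\emph{Step 3: summation.} For $M\le q$, put $T_M:=\sum_{m\le M}a_m$ and $T'_M:=\sum_{m\le M}a_m/\sqrt m$. Summation by parts and the monotonicity of $a_m$ give $\sum_{m\le M}m\delta_m\le T_M$ and
$$\sum_{m\le M}(a_m-a_{m+\lceil\sqrt m\rceil})\ll\sum_{m\le2M}\sqrt m\,\delta_m\ll T_M'.$$
Summing \eqref{rec} therefore gives
$$T_M\le q\eps\log M+O(q\eps+T'_M).$$
For any $m_0$ we have $T'_M\le m_0a_1+T_M/\sqrt{m_0}$. Taking $m_0$ to be a large constant shows that $Ma_M\le T_M\ll q\eps\log2M$. It follows that $T'_q\ll q\eps$, and hence that
\begin{equation}\label{Tq}
T_q\le q\eps(\log q+O(1)).
\end{equation}
Since $a_{\lceil q/2\rceil}\ll\eps\log q$, we may also fix $m\in[q/2,q]$ with $\delta_m\ll\eps(\log q)/q$.

\emph{Step 4: the new pair.} Let $x$ be a sample for $(Z_0,Z_1)$. For $i=0,1$, draw $G_i$ afresh from the conditional law of $G$ given $(\Omega_m,Z_i)$. Put $Y_i':=G_i^{-1}Z_i$ and $P_i:=G_i^{-1}x$. Then $\HH(Y_i')=\HH(Z_i|G_i)=y$ and $\II(G_0,Z_0;G_1,Z_1)=\delta_m$. So $\HH(Z_0,Z_1|G_0,G_1)\ge2y-\delta_m$. Using \eqref{pair} and the symmetry between the two indices,
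\begin{align*}
\HH(x|G_0,G_1)&=\HH(Z_0,Z_1|G_0,G_1)+\HH(x|Z_0,Z_1)-\HH(Z_0,Z_1|x,G_0,G_1)\\
&\ge2\II(Y_0';P_0)+\HH(X_*)-\eps_*-\delta_m\\
&\ge\eps_0+\HH(P_0)-\eps_*-\delta_m,
\end{align*}
where $\eps_0:=\dd(Y_0';Z_0^{-1}x)$. Put $Y':=G_0^{-1}G_1$, so that $Y'P_1=P_0$. Then
$$0\le\dd(Y';P_1)\le2\HH(P_0)-2\HH(x|G_0,G_1)\le2(\delta_m+\eps_*-\eps_0).$$
By \eqref{ext}, $\eps_0\ge\eps_*-4\eps/q$, so $q'\dd(Y';P_1)\ll q\eps$. The last display also gives $\eps_0\ll\eps$, so $h(P_1)\le h(X_*)+O(\eps)$ by \eqref{hmove}. Finally, \eqref{am} gives
$$\HH(Y')\ge\HH(G_1|G_0)\ge\HH(G)-\delta_m\ge\HH(Y_*)-T_q-O(\eps).$$
Thus $W(q')\le\Phi_{q'}(Y',P_1)\le W(q)+T_q+O(q\eps)$, and \eqref{Tq} completes the proof.
\end{proof}

\begin{corollary}\label{Wbound}
For all integers $q\ge2$ we have $W(q)\ll\log K\log q$.
\end{corollary}

\begin{proof}
Let $q_0$ be a large constant, and fix an integer $M\ge2q_0$. For $\sigma>0$, let $q(\sigma)$ minimise $g_\sigma(t):=W(t)-\sigma\log t$ over the integers $1\le t\le M$. Since $0\le W(t)\le(t+2)\log K$, we have $q(\sigma)\ge q_0$ when $\sigma=C\log K$ with $C$ large.

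Suppose that $q=q(\sigma)$ satisfies $q_0\le q\le\sqrt M$. Any pair satisfies $\dd(Y;X)\le\Phi_q(Y,X)-W(q-1)$, and $W(q)-W(q-1)<\sigma/(q-1)$. So a sufficiently good near-minimiser of $\Phi_q$ meets the hypotheses of Lemma \ref{square} with $\eps=\sigma/(q-1)$. The lemma gives $g_\sigma(q')\le g_\sigma(q)+O(\sigma\log\log q)$. Put $\sigma':=\sigma(1+(\log q)^{-1/2})$. For $t\le q^{3/2}$,
$$g_{\sigma'}(t)-g_{\sigma'}(q')\ge(\sigma'-\sigma)\log(q'/t)-O(\sigma\log\log q)>0.$$
Hence $q(\sigma')>q^{3/2}$.

Iterate this until $q(\sigma)>\sqrt M$. Since $\log q$ grows geometrically, $\sigma$ remains $O(\log K)$. Then $W(\lfloor\sqrt M\rfloor)\le W(q(\sigma))\le W(1)+\sigma\log M$, as required.
\end{proof}

We can now prove Proposition \ref{slowset}. Take $q=CN^4$, and a pair with $\Phi_q(Y,X)\le w:=W(q)+1\ll\log K\log N$. Then $\HH(Y)\ge\log|A|-w$. By \eqref{philow}, we have $h(X)\le w$ and, if $C$ is large, $\dd(Y;X)\le(8N)^{-2}$.

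Let $\nu$ and $\nu'$ be the laws of $X\xi$ and $YX\xi$. By Pinsker's inequality, the expectation of $\|Y\nu-\nu'\|_1$ is at most $2\dd(Y;X)^{1/2}$. So with probability at least $1/2$, $Y$ lies in
$$T:=\{g:\|g\nu-\nu'\|_1\le1/(2N)\}.$$

Next, by \eqref{hmove},
$$\HH(Y|X,YX\xi)\ge\HH(Y|X)-h(YX)\ge\log|A|-2w-2.$$
Conditioning also on whether $Y\in T$ loses at most $\log2$. Given $X=x$ and $YX\xi=z$, the variable $Y$ lies in $zA^{-1}x^{-1}$, so its entropy is at most $\log|A|$. Hence for some $x,z$, the set $A':=\{a\in A:za^{-1}x^{-1}\in T\}$ has size at least $e^{-4w-6}|A|$.

We have $xA'A'^{-1}x^{-1}\subset T^{-1}T$. So every $g\in x(A'A'^{-1})^Nx^{-1}$ satisfies $\|g\nu-\nu\|_1\le1$. Let $B$ be the set where $\nu\ge e^{-4w}/|A|$. Since $\nu\le1/|A|$ everywhere and $h(X)\le w$, Markov's inequality gives $\nu(B)\ge3/4$. Thus $g\nu(B)\ge1/4$ for each such $g$. But the sum of $g\nu(B)$ over the whole group is $|B|\le e^{4w}|A|$. Therefore $|(A'A'^{-1})^N|\le4e^{4w}|A|$, and the proposition is proved.

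\section{Milnor type lemmas}\label{milnor-sec}

In this section and the next, $\Gamma=\langle S\rangle$ is solvable. In a statement with a parameter $m$, we assume that $S$ is $L^Cm$-slow for a sufficiently large absolute $C$. Exponents written $O(1)$ do not depend on this $C$. An element of $S^t$ is said to have \emph{length} at most $t$.

We use two observations repeatedly. First, if $S$ is $n$-slow and $N\le\Gamma$, then $S^n\cap N$ is covered by $e^L$ sets $y(S^2\cap N)$ with $y\in S^n\cap N$. Second, there is the \emph{chain principle}: if $N_0<\dots<N_J$ are groups and $y_j\in N_j\setminus N_{j-1}$, then the $2^J$ subproducts of $y_J\cdots y_1$ lie in distinct left cosets of $N_0$.

A map $\rho$ from $S^M$ to a group is a \emph{local homomorphism} if $\rho(gh)=\rho(g)\rho(h)$ whenever $g,h,gh\in S^M$.

\begin{lemma}\label{milnor}
Let $N$ be normal in $\Gamma$, let $m\ge2$, and let $\rho$ be a local homomorphism on $S^M$, where $M=2L(m+4L)$. Then $\rho(S)$ normalises $\langle\rho(S^t\cap N)\rangle$ for some $t\in[m,m+4L]$.
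\end{lemma}

\begin{proof}
Otherwise these groups increase strictly along $t=m,m+2,\dots,m+4L$. By the chain principle, $\rho(S^M\cap N)$ then meets $2^{2L}$ left cosets of the first group. But it meets at most $e^L$ of them.
\end{proof}

For normal $N$, let $\len N$ be the least $t\ge2$ with $N=\langle S^t\cap N\rangle$. Taking $\rho$ to be the identity, we see that the normal closure of a subset of $S^m$ has $\len$ at most $m+4L$. In particular, as long as the lengths involved are $L^{O(1)}m$,
\begin{equation}\label{len}
\len[M,N]\le2\len M+2\len N+4L,\qquad\len N^{(i)}\le4^i(\len N+2L).
\end{equation}

\begin{lemma}[Few short elements force small derived length]\label{absolute}
There is an absolute $C_1$ with the following property. If $N$ is normal, $\len N\le m$ and $|S^{L^{C_1}m}\cap N|\le\exp(L^3)$, then $N$ has derived length $O(\log L)$.
\end{lemma}

\begin{proof}
By the chain principle, a chain of subgroups of $N$ generated by elements of length $L^{O(1)}m$ has fewer than $2L^3$ strict inclusions. Let $b=O(\log L)$ bound the derived lengths of solvable linear groups of degree at most $2L^3$. Let $j$ be least with $2^j\ge2L^3$. Put $T:=N^{(b)}$ and $k:=b+j+2$.

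By \eqref{len}, each factor $N^{(i)}/N^{(i+1)}$ with $i<k$ is generated by at most $2L^3$ elements. It therefore has a finite characteristic series whose factors are free abelian or elementary abelian, of rank at most $2L^3$. The group $T$ centralises all these factors, so $T/N^{(k)}$ is nilpotent.

We claim that for every normal $M$ and every $i\ge0$ there is a chain
$$M=M_0\ge\dots\ge M_{2^i}=[M,T^{(i)}],\qquad M_{t+1}\le[M_t,T],$$
whose terms have the form $[M,T^{(i_1)},\dots,T^{(i_s)}]$ with $i\ge i_1>\dots>i_s$. This is clear for $i=0$. To pass to $i+1$, concatenate the chains for $M$ and $[M,T^{(i)}]$. Then replace the last term $[M,T^{(i)},T^{(i)}]$ by $[M,T^{(i+1)}]$, which it contains by the three subgroups lemma.

Take $M=T$ and $i=j$. By \eqref{len}, every term has $\len$ at most $L^{O(1)}m$. So $M_t=M_{t+1}$ for some $t$, and nilpotency forces $M_t\le N^{(k)}$. Thus $N^{(k-1)}\le[T,T^{(j)}]\le N^{(k)}$. As $N$ is solvable, $N^{(k-1)}$ is trivial.
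\end{proof}

\begin{corollary}\label{abnormal}
A non-trivial normal subgroup $N$ with $\len N\le m$ contains a non-trivial abelian normal subgroup $B$ of $\Gamma$ with $\len B\le L^{O(1)}m$.
\end{corollary}

\begin{proof}
While $S^2\cap N^{(1)}\ne\{1\}$, replace $N$ by the normal closure of this set. This lowers the derived length, and the new group has $\len$ at most $4L+2$. When the process stops, $N^{(1)}$ has at most $e^L$ elements of length $L^{O(1)}m$. So $N$ has derived length $O(\log L)$ by Lemma \ref{absolute}. Take $B$ to be the last non-trivial term of its derived series, and use \eqref{len}.
\end{proof}

\section{Obtaining a lattice}\label{lattice-sec}

Let $V$ be an abelian normal subgroup of $\Gamma$, written additively, and put $E(t):=S^t\cap V$. We model the short elements of $V$ by a lattice on which short elements of $\Gamma$ act linearly.

\begin{lemma}[Lattice model]\label{lattice}
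Let $m\ge4$ and $m':=L^{12}m$. There exist a subgroup $H\le V$ normal in $\Gamma$, a lattice $\Lambda$ in a normed space of dimension $D<L$, a homomorphism $\pi:\Lambda\to V/H$, and a local homomorphism $\rho:S^m\to GL(\Lambda)$, with the following properties.
\begin{itemize}
\item[(i)] $\Lambda$ is generated by its vectors of norm at most $1$, and their images under $\pi$ include the image of $E(m)$.
\item[(ii)] $\pi$ is injective on the vectors of norm at most $L^3$, and the corresponding cosets of $H$ lie in $E(m')$. In particular $H\subset E(m')$.
\item[(iii)] For $g\in S^m$ we have $\pi(\rho(g)x)=g\pi(x)g^{-1}$ and $\|\rho(g)\|\le2L$. If $g$ centralises $\pi(\Lambda)$, then $\rho(g)=1$.
\item[(iv)] $H$ contains every subgroup lying in $E(m)$.
\item[(v)] $L^D\le|E(m')|/|E(m)|$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\theta:=L^{-3}$ and $M:=L^6m$. For $t\le M$, let $X_t$ be the set of characters $\chi$ of $V$ with $|\arg\chi|\le\theta$ on $E(t)$. Let $H_t$ be their common kernel. It increases with $t$ and contains every subgroup lying in $E(t)$. We first show that
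\begin{equation}\label{bohr}
\text{if }|\arg\chi(v)|\le1\text{ for all }\chi\in X_t,\text{ then }v\in E(m').
\end{equation}
It suffices to treat $t=M$. Since $|E(m')|\le e^L|E(2)|$, there is $j\ll L^4$ such that $B:=jE(M)$ satisfies $|B+E(M)|\le(1+\theta/10)|B|$. Let $\mu$ be the uniform measure on $B$. For $v\in E(M)$ we have $|\chi(v)-1||\hat\mu(\chi)|\le\theta/5$, so $|\hat\mu|\le1/2$ outside $X_M$. Let $\nu$ be the $(2L+4)$-fold convolution of $\mu$. Then $\hat\nu\ge0$, and $\int\hat\nu=\nu(0)\ge e^{-L}/|B|$ by Cauchy--Schwarz. By Plancherel, the complement of $X_M$ contributes at most $4^{-L-1}/|B|\le\nu(0)/4$ to this integral. Since $\cos1>1/2$, Fourier inversion gives $\nu(v)>0$ for $v$ as in \eqref{bohr}. This proves \eqref{bohr}.

For $m\le u\le t$, equip the formal real combinations $x=\sum_{v\in E(u)}x_v[v]$ with the seminorm
$$\|x\|_t:=\theta^{-1}\sup_{\chi\in X_t}\Big|\sum_vx_v\arg\chi(v)\Big|.$$
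Let $\Lambda(u,t)$ be the image of the integer combinations in the associated normed space. We have $\|[v]\|_t\le1$, and $[v]\mapsto v$ induces a homomorphism $\pi:\Lambda(u,t)\to V/H_t$. If $\pi(x)=0$, then every sum in the supremum is a multiple of the full angle. So $\ker\pi$ has no non-zero vector of norm at most $6L^3$. Together with \eqref{bohr}, this gives (i) and (ii) for $\Lambda(u,t)$. In particular $\Lambda(u,t)$ is discrete. Since $E(m')$ is covered by $e^L$ translates of $E(2)$, we also obtain:
\begin{itemize}
\item[($*$)] the points of $\Lambda(u,t)$ of norm at most $L^3$ are covered by $e^L$ translates of $\{[v]:v\in E(4)\}$.
\end{itemize}

Take $d\le L$ linearly independent generators $[v]$. They generate a lattice with covering radius at most $d/2$ in its span. By comparing volumes, it has at least $L^d$ points of norm at most $L^3-1$ with mutual distances at least $3$. By ($*$) we have $L^d\le e^L$, so the dimension is less than $L$. Adding the vectors $[v]$, $v\in E(m)$, to these points and using (ii) gives (v).

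It remains to choose $u$ and $t$. By ($*$) and the chain principle, there is $u$ with $m\le u\le(4L-1)m$ and $\Lambda(u+2m,5Lm)=\Lambda(u,5Lm)$. The seminorms decrease with $t$, so $\Lambda(u+2m,t)=\Lambda(u,t)$ for all $t\in[5Lm,M]$. The dimension drops fewer than $L$ times. So on some interval $[t_0,t_1]$ of length $2L^4m$ we have a single lattice $\Lambda$, of rank $D$, with increasing unit balls $K_t$.

Rounding to lattice points and using ($*$), we see that $K_{t_1}$ is covered by $e^L$ translates of $(1+L)K_{t_0}$. An element $v\in E(4)$ lies in $H_t$ exactly when $\|[v]\|_t=0$. Hence $H_{t_1}\cap E(4)\subset H_{t_0}$, and so $|H_{t_1}|\le e^L|H_{t_0}|$. Thus $|H_t|\vol K_t$ grows by a factor less than $2^{L^4}$ across the interval. Choose $t$ so that it grows by a factor less than $2$ between $t-2m$ and $t$.

Then $H_{t-2m}=H_t=:H$. This group is normal, because $sH_{t-2}s^{-1}\subset H_t$ for $s\in S$. Also $K_t\subset2LK_{t-2m}$. Indeed, the volume of a symmetric convex body lies between $1/D$ and $1$ times the product of the length of a central chord and the volume of the projection along that chord.

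We use the norm $\|\cdot\|_t$. For $g\in S^m$ and $v\in E(u)$, define $\rho(g)[v]:=[gvg^{-1}]$. Then $\|\rho(g)x\|_t\le\|x\|_{t-2m}\le2L\|x\|_t$. So $\rho(g)$ is a well defined endomorphism of $\Lambda$ which lifts conjugation by $g$. The vector $\rho(gh)[v]-\rho(g)\rho(h)[v]$ lies in $\ker\pi$ and has norm $O(L^2)$, so it vanishes. Hence $\rho$ is a local homomorphism. The last assertion of (iii) follows in the same way.
\end{proof}

\begin{lemma}[Virtually unipotent action]\label{action}
There is an absolute $C_2$ such that, if $m\ge L^{C_2}$ in Lemma \ref{lattice}, then the following hold.
\begin{itemize}
\item[(a)] $\Gamma^{(k)}$ centralises $\pi(\Lambda)$, where $k=O(\log L)$ depends only on $L$.
\item[(b)] $\langle\rho(S)\rangle$ has a subgroup $\Delta$ of index $L^{O(D)}$ such that $\|\rho(g)-1\|\le1/L$ whenever $g$ has length at most $m/L^6$ and $\rho(g)\in\Delta$.
\end{itemize}
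\end{lemma}

\begin{proof}
(a) We build a chain $0=W_0<W_1<\dots$ of $\rho(S)$-invariant rational subspaces. Given a proper $W_i$, let $x$ be a shortest non-zero vector of the quotient lattice, of quotient norm $\lambda$. Let $W_{i+1}/W_i$ be the span of $\rho(S^L)x$. This is invariant because $D<L$. It has a basis of lattice vectors of norm at most $2L\lambda$. Elements of $S^m$ send these to lattice vectors of norm at most $4L^2\lambda$, and there are at most $(9L^2)^L$ such vectors.

So $S^m$ induces at most $\exp(L^3)$ automorphisms of $\pi(\Lambda\cap W_{i+1})/\pi(\Lambda\cap W_i)$. By Lemma \ref{absolute}, $\Gamma$ acts on this section through a group of derived length $O(\log L)$. The automorphisms of $\pi(\Lambda)$ which act trivially on all these sections form a nilpotent group of step less than $L$. Its derived length is also $O(\log L)$, and (a) follows.

(b) By Lemma \ref{milnor}, there are $t_0=2$ and $t_{i+1}\in[4t_i,4t_i+4L]$ such that $N_i:=\langle\rho(S^{t_i}\cap\Gamma^{(i)})\rangle$ is normal in $N_0=\langle\rho(S)\rangle$ for $i\le k$. Then $[N_i,N_i]\le N_{i+1}$, and $N_k$ is trivial by (a). So $N_0$ is solvable.

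Choose a prime $3L^2<p\le6L^2$. Let $\Delta$ be the kernel of the action of $N_0$ on the sum of the composition factors of $\Lambda/p\Lambda$. By the P\'alfy--Wolf theorem, its index is at most $p^{9D/4}$.

Let $g$ be as in (b). Then $\|\rho(g)^j\|\le2L$ for $|j|\le L^6$. The traces of these powers are congruent to $D$ modulo $p$ and have magnitude at most $2L^2$, so they equal $D$. Hence $\rho(g)$ is unipotent, and $j\mapsto\rho(g)^j$ is a polynomial of degree less than $L$. Let $T$ be its maximum norm on the real interval $[-L^6,L^6]$. By Markov's inequality for polynomials, its derivative there has norm at most $T/L^4$. So $T\le2L+T/L^4$, which gives $T\le3L$ and $\|\rho(g)-1\|\le3/L^3$.
\end{proof}

\begin{remark}\label{flag}
Fix any norm, and let $b_1,\dots,b_D$ realise the successive minima of $\Lambda$. Let $\Lambda_j$ be the intersection of $\Lambda$ with the span of $b_1,\dots,b_j$. An endomorphism of $\Lambda$ of norm less than $1$ maps each $\Lambda_j$ into $\Lambda_{j-1}$. So any product of $D$ such endomorphisms is zero.
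\end{remark}

\section{Reducing the derived length}

We now prove Proposition \ref{reduce}. Let $m=L^{C_3}$, where $C_3$ is large and the exponent defining $R$ is larger still.

Start with $N=\{1\}$. While there is a normal subgroup $N'\ge N$ with $N'\subset S^{m+2}N$ and $|SN'|\ge2|SN|$, replace $N$ by $N'$. By slowness, this stops within $2L$ steps. Now let $N'\ge N$ be any normal subgroup inside $S^{m+2}N$. Then $SN$ fills more than half of some coset of $N'$, so $N'\subset S^2N$. Let $H_0$ be maximal among these $N'$. Then $H_0\subset S^R$, and $\Gamma/H_0$ has no non-trivial normal subgroup inside $S^m$. We pass to this quotient.

Call a length \emph{short} if it is $L^{O(1)}$, with exponent independent of $C_3$. In any application of Lemma \ref{lattice} to $\Gamma$ with a short parameter, the group $H$ is trivial. Let $M:=\Gamma^{(k)}$ with $k$ as in Lemma \ref{action}, and let $Z$ be the centre of $M$. Lemmas \ref{lattice} and \ref{action} give two facts.
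\begin{itemize}
\item[(1)] No non-trivial subgroup of $Z$ consists of short elements.
\item[(2)] An abelian normal subgroup $V\le M$ with $\len V$ short lies in $Z$.
\end{itemize}

We claim that $M^{(1)}\le Z$. This gives $\Gamma^{(k+2)}=\{1\}$, and so proves the proposition. Suppose the claim fails. By \eqref{len} and Corollary \ref{abnormal}, $M^{(1)}Z/Z$ contains a non-trivial abelian normal subgroup $\bar B$ of $\Gamma/Z$ with $\len\bar B$ short. Let $B$ be the normal closure in $\Gamma$ of short lifts of its generators. Then $\len B$ is short, $B\le M^{(1)}Z$, and $[B,B]\le Z$.

Apply Lemmas \ref{lattice} and \ref{action} to $\bar B\le\Gamma/Z$, with a short parameter at least $\len\bar B$. Let $\bar H$ be the resulting finite subgroup. For a short generator $b$ of $B$, the map $f\mapsto[f,b]$ defines a homomorphism from $\bar H$ to $Z$ with short values. By (1) it is trivial. So the preimage of $\bar H$ is central in $BZ$, and is therefore abelian. Applying (2) to the normal closure of short lifts of the elements of $\bar H$ shows that $\bar H$ is trivial.

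Lemma \ref{action}(a) now gives $[M,B]\le Z$. By the three subgroups lemma, $M^{(1)}$ centralises $B$. Since $B\le M^{(1)}Z$, the group $B$ is abelian. Then $B\le Z$ by (2), which contradicts $\bar B\ne\{1\}$.

\section{Conclusion of the argument}\label{concl-sec}

It remains to prove Proposition \ref{lift}. Let $(\bar U,\bar F)$ be the chart on $\Gamma/V$, with balls $\bar B(t)$. Apply Lemmas \ref{lattice} and \ref{action} with $L^{C_2+7}m$ in place of $m$. We work modulo $H$ and pull the new chart back at the end, which multiplies its size by $|H|$. The bound on $D$ follows from Lemma \ref{lattice}(v). By John's theorem, we may fix a Euclidean norm with $L^{-1/2}\|x\|\le|x|\le\|x\|$. Operator norms now refer to this norm.

Choose lifts $\sigma(a)\in S^m$ of the elements $a\in\bar U$, with $\sigma(1)=1$. Write $\rho(a):=\rho(\sigma(a))$. Since $\rho$ is trivial on $E(3m)$, this map respects products and inverses within $\bar U$. Discard those $a$ with $\rho(a)\notin\Delta$. What remains is still a chart. By \eqref{prod}, \eqref{doub} and the pigeonhole principle, its size has dropped by a factor of at most $L^{O(d+D)}$.

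We now have $\|\rho(a)-1\|\le1/2$ on $\bar U$. If $J|a|\le1/2$, then $a,\dots,a^J\in\bar U$. The identity $\rho(a)^J-1=(\rho(a)-1)\sum_{j<J}\rho(a)^j$ then gives $\|\rho(a)-1\|\le1/J$. Hence
\begin{equation}\label{lip}
\|\rho(a)-1\|\le4|a|.
\end{equation}

\emph{Smoothing the cocycle.} For $a,b\in\bar B(1)$, write $\sigma(a)\sigma(b)=\pi(\omega(a,b))\sigma(ab)$ with $|\omega(a,b)|\le1$. By Lemma \ref{lattice}(ii), when $|a|+|b|+|y|\le1/2$ we have
\begin{equation}\label{cocycle}
\omega(a,b)+\omega(ab,y)=\rho(a)\omega(b,y)+\omega(a,by).
\end{equation}
Put $w(y):=\max(1/100-|y|,0)$ on $\bar U$, and $w:=0$ elsewhere. Let $\mu$ be the probability measure proportional to $w^{d+1}$. H\"older's inequality and \eqref{doub} give $\sum_{w>0}w^d\ll\sum w^{d+1}$. By (C1), translating $\mu$ on either side by $a$ therefore changes it by $O(L|a|)$ in $\ell^1$.

Define $\beta(a):=\sum_y\mu(y)\omega(a,y)$. For $|a|+|b|\le1/4$, averaging \eqref{cocycle} gives
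\begin{align*}
\omega_1(a,b)&:=\omega(a,b)+\beta(ab)-\beta(a)-\rho(a)\beta(b)\\
&=\sum_y\mu(y)\big(\omega(a,by)-\omega(a,y)\big).
\end{align*}
So $|\omega_1(a,b)|$ is at most $2$ and is $O(L|b|)$. The function $\omega_1$ again satisfies \eqref{cocycle} when the three norms sum to at most $1/10$. Define $\gamma(a):=\sum_y\mu(y)\rho(y)^{-1}\omega_1(y,a)$. For $a,b\in\bar B(1/100)$, the identity for the triple $(y,a,b)$ gives
\begin{align*}
\omega_2(a,b)&:=\omega_1(a,b)+\gamma(ab)-\gamma(a)-\rho(a)\gamma(b)\\
&=\rho(a)\sum_y\mu(y)\big(\rho(ya)^{-1}\omega_1(ya,b)-\rho(y)^{-1}\omega_1(y,b)\big).
\end{align*}
Thus $|\omega_2(a,b)|\ll L^2|a||b|$.

\emph{The new chart.} Let $U_0$ be the set of elements $g=\pi(x)\sigma(\bar g)$ with $|x|\le100$ and $\bar g\in\bar B(1/100)$. By Lemma \ref{lattice}(ii), this representation is unique, and the preimage of $U_0$ in $\Gamma$ lies in $S^{Rm}$. Put $f(g):=x+\beta(\bar g)+\gamma(\bar g)$. Then $|f(g)-x|\le4$ and $f(1)=0$. Whenever $g,h,gh\in U_0$,
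\begin{equation}\label{f}
f(gh)-f(g)-\rho(\bar g)f(h)=\omega_2(\bar g,\bar h)=O(L^2|\bar g||\bar h|).
\end{equation}
Let $\lambda:=C_4L^2$ with $C_4$ large. On $U:=U_0\cap U_0^{-1}$ define
$$F(g):=\lambda\Big(\bar F(\bar g),\ \tfrac12\big(f(g)-f(g^{-1})\big)\Big)\in\R^{d+D}.$$

We verify (C1). If $|F(g)|\le1$, then \eqref{lip} and \eqref{f} with $h=g^{-1}$ show that $|\bar g|$ and $|f(g^{\pm1})|$ are $O(|F(g)|/\lambda)$. In particular, $g^{\pm1}$ have $|x|\le5$. If also $|F(h)|\le1$, it follows that $gh$ and $h^{-1}g^{-1}$ lie in $U_0$. By \eqref{lip} and \eqref{f},
$$|F(gh)-F(g)-F(h)|\ll L^2\lambda^{-1}|F(g)||F(h)|.$$
This gives (C1) when $C_4$ is large.

We verify (C2). A commutator $z$ of $d+1$ elements of $B(1/10)$ has $|\bar z|=0$. Let $h\in B(1/10)$ and $z':=[z,h]$, so that $|\bar z'|=0$ as well. The error in \eqref{f} vanishes when either argument has image of norm zero. Applying $f$ to $zh=hzz'$ therefore gives
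$$f(z')=(\rho(\bar h)^{-1}-1)f(z).$$
By Remark \ref{flag}, $f$ vanishes after $D$ further commutations, and then so does $F$.

Finally we bound the size. Consider the elements $g$ with $|x|\le1$ and $|\bar g|\le10^{-4}$. By \eqref{doub}, there are at least $L^{-O(d+D)}s|E(2)|/|H|$ of them. For a proportion $L^{-O(d+D)}$ of these, the vectors $(\bar F(\bar g),f(g))$ lie in a single set of diameter $\lambda^{-3}$. If $g,g'$ are two such elements, then $h:=g^{-1}g'$ lies in $U$. By \eqref{quot} we have $|\bar h|\le2\lambda^{-3}$, and by \eqref{f} we have $|f(h^{\pm1})|\ll L^2\lambda^{-3}$. So $h\in B(1/10)$. This proves Proposition \ref{lift}, and with it Theorem \ref{main}.

\section{Coset coverings and residually solvable groups}

\begin{proof}[Proof of Theorem \ref{cosets}]
We use the set-up of Section \ref{key-sec}, but with $l':=\lceil C\log L\rceil$ and $n:=L^{C_5}$ for a large constant $C_5$. Now $\kappa=O(\log K\log L)$.

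By \eqref{len}, there is a single $m=L^{O(1)}$, which we take to be at least $L^{C_2+7}$, such that $E_i(m)$ generates $V_i$ for every $i$. Apply Lemmas \ref{lattice} and \ref{action} to each $V_i$ with this $m$. Each resulting map $\pi_i:\Lambda_i\to V_i/H_i$ is onto. By \eqref{layers}, the ranks satisfy $\sum_iD_i\le\kappa/\log L\ll\log K$.

By the pigeonhole principle, there is $S'\subset S_0$ with $|S'|\ge e^{-O(\kappa)}|S_0|$ and $\rho_i(S'^{-1}S')\subset\Delta_i$ for all $i$. Put $\Gamma_1:=\langle S'^{-1}S'\rangle$. By \eqref{coverA} and the covering lemma, $A$ is covered by $e^{O(\kappa)}$ left cosets of $\Gamma_1$.

By Lemma \ref{action}(b) and Remark \ref{flag}, each $V_i/H_i$ has a series of $D_i$ cyclic factors on which $\Gamma_1$ acts trivially. So $\Gamma_1$ has a normal series whose factors are finite, apart from $O(\log K)$ central cyclic factors. By theorems of Baer and Hall \cite[\S14.5]{robinson}, a group is finite-by-nilpotent if and only if some term $Z_j$ of its upper central series has finite index. This class is therefore closed under extensions with finite or central kernel, and so contains $\Gamma_1$. The quotient of $\Gamma_1$ by its finite torsion subgroup is as required.
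\end{proof}

\begin{proof}[Proof of Corollary \ref{resid}]
Let $m$ and $s$ be the bounds for the power and the step in Theorem \ref{main}, with $l_*=\log\log K$. Choose a homomorphism $\phi$ to a solvable group which is injective on $A^{\pm2^{s+3}m}$. Apply the theorem to $\phi(A)$, and discard any $u_i$ with $N_i<1$.

Lift $H$ and the $u_i$ to $A^{\pm m}$. By injectivity, the lift of $H$ is a subgroup. It is normalised by the lifts of the $u_i$ and contains their $(s+1)$-fold commutators. By induction on word length, the lifted progression lies in $A^{\pm m}$, so $\phi$ is injective on its cube. The translating elements may be taken in $\phi(A^{\pm(m+1)})$, so the coverings lift as well.
\end{proof}

\appendix

\section{A lower bound}\label{lower}

Lovett and Regev \cite[Theorem 1.4]{lr} proved the following. For every $b\ge1$ and all large $n$, there is a finite set $A\subset\R^n$ of doubling at most $K=5^n$ such that every generalised arithmetic progression of rank at most $bn$ and cardinality at most $|A|$ contains at most $n^{-n/(25b)}|A|$ points of $A$.

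Suppose that this $A$ is $M$-controlled by a coset nilprogression $Q$ of rank $r\le bn$. In $\R^n$, such a $Q$ is a generalised arithmetic progression. If $|Q|\le|A|$, then $M\ge n^{n/(25b)}$.

Otherwise, halve the side lengths one at a time until we reach a progression $Q'$ with $|A|/3\le|Q'|\le|A|$. Then $|Q+Q'|\le2^r|Q|\le3\cdot2^rM|Q'|$. By the covering lemma, $Q$ is covered by $3\cdot4^rM$ translates of $Q'$. Hence $3\cdot4^rM^2\ge n^{n/(25b)}$.

In both cases $M\ge K^{(c/b)\log\log K}$ for large $n$.

\begin{thebibliography}{99}

\bibitem{bgt} E. Breuillard, B. Green, T. Tao, \emph{The structure of approximate groups}, Publ. Math. IH\'ES 116 (2012), 115--221.

\bibitem{cs} E. Croot, O. Sisask, \emph{A probabilistic technique for finding almost-periods of convolutions}, Geom. Funct. Anal. 20 (2010), 1367--1396.

\bibitem{dob} E. Dobrowolski, \emph{On the maximal modulus of conjugates of an algebraic integer}, Bull. Acad. Polon. Sci. 26 (1978), 291--292.

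\bibitem{eberhard} S. Eberhard, \emph{A note on nonabelian Freiman--Ruzsa}, arXiv:1511.06758.

\bibitem{em} S. Eberhard, E. Maini, \emph{The growth of residually soluble groups}, arXiv:2511.07018.

\bibitem{emps} S. Eberhard, B. Murphy, L. Pyber, E. Szab\'o, \emph{Growth in linear groups}, arXiv:2107.06674.

\bibitem{gleason} A. Gleason, \emph{Groups without small subgroups}, Ann. of Math. 56 (1952), 193--212.

\bibitem{ggmt} W. T. Gowers, B. Green, F. Manners, T. Tao, \emph{On a conjecture of Marton}, Ann. of Math. 201 (2025); and \emph{Marton's conjecture in abelian groups with bounded torsion}, arXiv:2404.02244.

\bibitem{gr} B. Green, I. Ruzsa, \emph{Freiman's theorem in an arbitrary abelian group}, J. Lond. Math. Soc. 75 (2007), 163--175.

\bibitem{jt} Y. Jing, C.-M. Tran, \emph{Convex models and quantitative structures of approximate groups}, arXiv:2612.50744.

\bibitem{lr} S. Lovett, O. Regev, \emph{A counterexample to a strong variant of the Polynomial Freiman--Ruzsa conjecture in Euclidean space}, arXiv:1612.03332.

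\bibitem{mw} O. Manz, T. Wolf, \emph{Representations of solvable groups}, Cambridge University Press, 1993.

\bibitem{milnor} J. Milnor, \emph{Growth of finitely generated solvable groups}, J. Differential Geom. 2 (1968), 447--449.

\bibitem{newman} M. F. Newman, \emph{The soluble length of soluble linear groups}, Math. Z. 127 (1972), 59--70.

\bibitem{quant} \emph{The quantitative structure of approximate groups}, preprint, arXiv:2612.19666.

\bibitem{raghavan} R. Raghavan, \emph{Improved bounds for the Freiman--Ruzsa theorem}, arXiv:2512.11217.

\bibitem{robinson} D. J. S. Robinson, \emph{A course in the theory of groups}, 2nd ed., Springer, 1996.

\bibitem{sanders} T. Sanders, \emph{On a nonabelian Balog--Szemer\'edi-type lemma}, J. Aust. Math. Soc. 89 (2010), 127--132.

\bibitem{tao} T. Tao, \emph{Freiman's theorem for solvable groups}, arXiv:0906.3535.

\bibitem{t1} M. Tointon, \emph{Polylogarithmic bounds in the nilpotent Freiman theorem}, arXiv:1812.06735.

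\bibitem{t2} M. Tointon, \emph{Approximate subgroups of residually nilpotent groups}, arXiv:1509.03876.

\bibitem{wilson} J. S. Wilson, \emph{The gap in the growth of residually soluble groups}, Bull. Lond. Math. Soc. 43 (2011), 576--582.

\end{thebibliography}

\end{document}
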